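\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,square]{natbib}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\FULL}{\mathrm{FULL}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\allowdisplaybreaks

\begin{document}
\title{Persuasion and Incentives Beyond Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When the actions in a Bayesian persuasion problem are symmetric, one Lagrange multiplier describes the optimal scheme, with or without payments. We determine what can be done efficiently when the actions are independent but otherwise arbitrary. For zero, non-negative, budget-balanced and unrestricted payments alike, we give a fully polynomial approximation scheme. It is exactly persuasive, its guarantee is multiplicative, and it assumes nothing about the marginals. The best previous algorithms either relaxed persuasiveness, or lost a constant factor and needed a further hypothesis. We also show that some loss is necessary: in each of the four models, sampling the optimal recommendation in a single given state is $\#\mathsf P$-hard. This answers a question of Dughmi and Xu.
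\end{abstract}

\section{Introduction}
\label{sec:intro}

A principal who cares about an agent's decision can control what the agent learns, and she can also offer money. \citet{DNPW19} studied the two instruments together using Lagrangian duality. Their main results concern priors that treat all actions symmetrically, where the optimal policy turns out to be very simple. Alternatives such as different products, stocks or treatments are seldom symmetric, however. This paper removes the symmetry assumption for independent actions, and identifies the computational price of doing so.

\paragraph{The Persuasion Model and Payments.}
We work in the model of \citet{KG11}. A sender observes a random state of nature and recommends one of $n$ actions to a receiver, according to a scheme announced in advance. The scheme is \emph{persuasive} if obeying is a best response. As in \citet{DNPW19}, obedience may come with a payment, and payments may be required to be zero, non-negative or budget balanced, or be left unrestricted. The non-negative model has recently also arisen from cheap talk with payment commitments \citep{Gef26}.

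\paragraph{Symmetric and Independent Actions.}
For symmetric priors, \citet{DNPW19} show that an optimal scheme maximizes, state by state, the sender's payoff plus a fixed multiple of the receiver's payoff. With unrestricted payments the multiple is $n/(n-1)$. Without payments, exact polynomial-time algorithms are known for i.i.d.\ actions \citep{DX16} and for several other symmetric families \citep{GHHS21}.

Much less is known for independent, non-identical actions, even without payments. \citet{DX16} prove that the optimal \emph{value} is $\#\mathsf P$-hard to compute. They leave open whether the optimal \emph{scheme} can nevertheless be sampled efficiently, as the optimal auction of \citet{Mye81} can. Two approximation results are available. The first, also due to \citet{DX16}, applies to any prior with bounded payoffs, but it loses an additive $\eps$ both in utility and in persuasiveness. The second, due to \citet{GHHS21}, is exactly persuasive and has a ratio approaching $1-1/e$. It requires that an optimal scheme give the receiver, after every signal, at least the prior mean of her best action. (It also handles a limit on the number of signals, which we do not consider.) Recent work of \citet{JWX26} on product priors concerns a different question, the loss from signaling about each coordinate separately.

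\paragraph{Duality as a Guide to Sampling.}
Our sender hides the true state in a short list of decoys, shows the list to the receiver, and then persuades optimally given the resulting posterior. This is exactly persuasive however the decoys are distributed. Planting the true state in a sample is an idea of \citet{DX16}, who draw the sample from the prior. We draw it from another distribution and reweight, as in conditional importance sampling \citep{ADH10}.

The difficulty is to choose the decoys, since persuasiveness can rest on exponentially rare states. Every choice of Lagrange multipliers marks certain states as important. We show that polynomially many choices, found by the ellipsoid method, cover all the others. The ellipsoid method has been run with sampled or approximate oracles in mechanism design \citep{CDW12,CDW13}. Here a sampled subgradient is not accurate enough, and the main new step is to compute a cut that stays valid when \emph{any} small set of states is deleted.

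\paragraph{Our Results.}
Write $\OPT$ for the sender's optimal utility and $\FULL$ for her utility from revealing the state. For independent actions with explicit marginals, and in each of the four payment models, we prove the following.
\begin{itemize}
\item An exactly persuasive scheme with utility at least $\OPT-\eps(\OPT-\FULL)$ can be implemented in time polynomial in the input length and $1/\eps$ (Proposition~\ref{prop:main}). For non-negative sender payoffs this is a $(1-\eps)$-approximation.
\item Unless $\mathsf P^{\#\mathsf P}=\mathsf{BPP}$, no optimal scheme can be implemented in polynomial time, and $1/\eps$ above cannot be replaced by $\log(1/\eps)$. This holds even with three types per action (Proposition~\ref{prop:hard}).
\end{itemize}
Thus the efficiently computable rules of the symmetric case have no exact counterpart for independent actions, but they can be matched to any inverse-polynomial accuracy.

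Section~\ref{sec:dual} sets up the dual and the list scheme, and Section~\ref{sec:examples} illustrates the obstacles. Section~\ref{sec:reduction} reduces persuasion under an \emph{arbitrary} prior to a sampling problem, which Section~\ref{sec:independent} solves for independent actions and for some correlated priors. Section~\ref{sec:hard} proves the lower bound.

\section{Preliminaries}
\label{sec:prelim}

\paragraph{Bayesian persuasion.}
A state $\theta$ is drawn from a prior $\mu$ with finite support $\Theta$. There are $n\ge2$ actions, and action $i$ gives $s_\theta(i)$ to the sender and $r_\theta(i)$ to the receiver. A (direct) scheme recommends $i$ in state $\theta$ with probability $\phi_\theta(i)$. Let $i^*(\theta)$ be the receiver's best action in state $\theta$, with ties broken first in the sender's favor and then by index. Then $\FULL=\E[s_\theta(i^*(\theta))]$.

\paragraph{Payments.}
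The receiver is paid only if she obeys. Following \citet{DNPW19}, payments may be random, and we record the ex ante expected amount $P(i)$ paid along with recommendation $i$. The vector $P$ must lie in a cone $\mathcal P$. This cone is $\{0\}$, $\R^n_+$, $\{P:\sum_iP(i)=0\}$ or $\R^n$, for zero, non-negative, budget-balanced and unrestricted payments respectively.

\paragraph{Independent actions.}
Here $\theta=(\theta_1,\dots,\theta_n)$ has independent coordinates, and both payoffs of action $i$ depend only on its \emph{type} $\theta_i\in[m]$. The input lists the probability and the two payoffs of each type of each action, as rationals in binary.

\paragraph{Implementation.}
An algorithm \emph{implements} a scheme if, given the instance and $\theta$, it samples the recommendation and the payment. Utility is averaged over the state and the algorithm's randomness. We allow exact sampling from an explicitly listed rational distribution, which fair coins achieve in expected polynomial time.

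\paragraph{Normalization.}
Scaling all payoffs and payments by a common factor changes nothing. Subtracting $s_\theta(i^*(\theta))$ from every sender payoff in state $\theta$ lowers the utility of every scheme by $\FULL$. This motivates the following definition, in which $\mu$ need not be a product.

\begin{definition}
An instance is \emph{normalized of size $L$} if $s_\theta(i^*(\theta))\ge0$ for all $\theta$, and the following hold with $B=2^L$: we have $n\le L$; states are strings of at most $L$ bits with $\mu_\theta\ge1/B$; and payoffs are integers in $[-B,B]$ computable in time polynomial in $L$.
\end{definition}

Until the end of Section~\ref{sec:reduction} we fix a normalized instance and one of the four payment models.

\section{Lagrangian Duality and Shortlists}
\label{sec:dual}

\subsection{The linear program and its partial dual}
For a non-negative measure $\nu$ on $\Theta$, not necessarily of mass one, let $\OPT(\nu)$ be the value of
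\begin{align*}
\LP(\nu):\qquad \max\ \ &\sum_{\theta,i}\nu_\theta\phi_\theta(i)s_\theta(i)-\sum_iP(i)\\
\text{s.t.}\ \ &P(i)+\sum_\theta\nu_\theta\phi_\theta(i)\big(r_\theta(i)-r_\theta(j)\big)\ge0\qquad\forall i\ne j,\\
&\phi_\theta\in\Delta_n\quad\forall\theta,\qquad P\in\mathcal P .
\end{align*}
The sender's problem is $\LP(\mu)$, so $\OPT=\OPT(\mu)$. Let $d=n(n-1)$. For multipliers $\lambda=(\lambda_{ij})_{i\ne j}\in\R^d_+$ define the \emph{score} $F_\lambda$, the top score $G_\lambda$, and the dual objective $D_\nu$ by
\[
F_\lambda(\theta,i)=s_\theta(i)+\sum_{j\ne i}\lambda_{ij}\big(r_\theta(i)-r_\theta(j)\big),\qquad
G_\lambda(\theta)=\max_iF_\lambda(\theta,i),\qquad
D_\nu(\lambda)=\sum_\theta\nu_\theta G_\lambda(\theta).
\]
The function $G_\lambda(\theta)$ is convex in $\lambda$. It is also non-negative, because $F_\lambda(\theta,i^*(\theta))\ge s_\theta(i^*(\theta))\ge0$.

Let $\Lambda\subseteq\R^d_+$ be the set of multipliers whose $n$ row sums $\sum_j\lambda_{ij}$ are unconstrained (zero payments), at most one (non-negative payments), equal to each other (budget balance), or equal to one (unrestricted payments). The next observation is the partial dual of \citet{DNPW19}.

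\begin{observation}\label{obs:dual}
For every $\nu$, we have $\OPT(\nu)=\min_{\lambda\in\Lambda}D_\nu(\lambda)\ge0$.
\end{observation}
\begin{proof}
Recommending $i^*(\theta)$ with no payment is feasible. The Lagrangian is
\[
\sum_{\theta,i}\nu_\theta\phi_\theta(i)F_\lambda(\theta,i)+\sum_iP(i)\Big(\sum_j\lambda_{ij}-1\Big).
\]
The first term has maximum $D_\nu(\lambda)$. The second has supremum $0$ over $\mathcal P$ if $\lambda\in\Lambda$, and $+\infty$ otherwise. Now apply strong duality.
\end{proof}

\subsection{A finite set of multipliers}
Put $R=(2Bd)^d$, $\Lambda_R=\Lambda\cap[0,R]^d$ and $Q=((4B+1)^{d+1}+d)^d$. Both $\log R$ and $\log Q$ are polynomial in $L$.

\begin{lemma}\label{lem:vertices}
There is a set $V\subseteq\Lambda_R$ with $|V|\le Q$ such that, for every $\nu$:
\begin{enumerate}
\item[(a)] an affine function that is at most $D_\nu$ on $V$ is at most $D_\nu$ on $\Lambda_R$;
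\item[(b)] $\OPT(\nu)=\min_{\lambda\in\Lambda_R}D_\nu(\lambda)$.
\end{enumerate}
Moreover, either $\OPT=0$ or $\OPT\ge1/(BR)$.
\end{lemma}
\begin{proof}
The hyperplanes $F_\lambda(\theta,i)=F_\lambda(\theta,j)$ divide $\Lambda$ into closed cells, on each of which every $G_\lambda(\theta)$ is affine. These hyperplanes, and those defining $\Lambda$, have integer coefficients in $[-2B,2B]$. So there are at most $(4B+1)^{d+1}$ of them. Let $V$ consist of the vertices of the cells after they are intersected with $[0,R]^d$. Each such vertex is determined by $d$ hyperplanes, which gives $|V|\le Q$. Part (a) holds cell by cell.

The cells lie in the orthant and $D_\nu\ge0$, so $D_\nu$ attains its minimum over $\Lambda$ at a vertex $v$ of one of the original cells. By Cramer's rule, the coordinates of $v$ have numerators and a common denominator of size at most $R$. This proves (b). It also shows that each $G_v(\theta)$ is $0$ or at least $1/R$, which gives the last claim.
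\end{proof}

\subsection{The shortlist scheme}
Let $\rho$ be a distribution with full support on $\Theta$. To a list $\vec\theta=(\theta^1,\dots,\theta^K)$ we associate the measure
\begin{equation}\label{eq:nu}
\nu=\frac1K\sum_{k=1}^K\frac{\mu_{\theta^k}}{\rho_{\theta^k}}\,\delta_{\theta^k}.
\end{equation}
When the entries are i.i.d.\ from $\rho$, we call $\nu$ a \emph{$(\rho,K)$-sample}.

\begin{definition}[Shortlist scheme]
Given $\theta$, draw $K-1$ independent decoys from $\rho$, insert $\theta$ at a uniformly random position, and announce the list. Compute an optimal solution $(\phi,P)$ of $\LP(\nu)$ by a rule depending only on the list. Recommend $i\sim\phi_\theta$ and offer the payment $P(i)/\sum_{\theta'}\nu_{\theta'}\phi_{\theta'}(i)$.
\end{definition}

If $\phi$ never recommends $i$, feasibility forces $P(i)\ge0$, and we may move this amount to an action that is recommended. So we assume $P(i)=0$ for such $i$.

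\begin{lemma}\label{lem:shortlist}
The shortlist scheme is persuasive and meets the payment constraint, even conditionally on the list. Its utility is $\E[\OPT(\nu)]$, where $\nu$ is a $(\rho,K)$-sample.
\end{lemma}
\begin{proof}
The probability that the state is $\theta$ and the list is $\vec\theta$ equals
\[
\frac1K\sum_{k:\,\theta^k=\theta}\mu_\theta\prod_{l\ne k}\rho_{\theta^l}=\nu_\theta\prod_{l=1}^K\rho_{\theta^l}.
\]
Hence the posterior given the list is proportional to $\nu$, and the constraints of $\LP(\nu)$ are exactly the required conditions. The list contributes $\OPT(\nu)\prod_l\rho_{\theta^l}$ to the sender's utility.
\end{proof}

Averaging over lists gives a feasible solution of $\LP(\mu)$ with the same utility. So the list need not actually be shown, and the scheme can be regarded as direct.

\section{Illustrative Examples}
\label{sec:examples}

In both examples there are no payments. The sender gets $1$ if the receiver takes a \emph{target} action and $0$ otherwise. The target gives the receiver $0$, and $q\le1/2$ should be thought of as exponentially small.

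\subsection{Decoys from the prior are not enough}
Let one rival action give the receiver $q$ with probability $1-q$, and $-1$ with probability $q$. Its mean is $-q^2$, so revealing nothing gives $\OPT=1$. If $\rho=\mu$, then with probability at least $1-Kq$ the list misses the rare state, and the receiver takes the rival. The utility is thus at most $Kq$.

The dual detects the problem. Put the multiplier $1/q$ on the target's constraint and $0$ on the other. Then $G_\lambda$ is $0$ in the common state and $1+1/q$ in the rare one. This suggests drawing decoys in proportion to $\mu_\theta G_\lambda(\theta)$.

\subsection{There may be no slack}
A standard way to absorb sampling error is to tighten the constraints slightly. Let two independent rivals each give the receiver $1$ with probability $1-q$, and $-1$ with probability $q$. Recommend the target whenever some rival is low, and also on a mass $q^2$ of the remaining state. This is persuasive and earns $2q$.

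Now demand that the target beat each rival by a margin $\alpha>0$. The rivals' payoffs have a negative sum only when both are low. Adding the two constraints therefore shows that the target is recommended with probability at most $q^2/\alpha$. Any inverse-polynomial margin destroys almost all the value, so we will never perturb the constraints.

\section{Near-Optimal Signaling from Score Samplers}
\label{sec:reduction}

\begin{definition}
A \emph{score sampler with overhead $C\ge1$} is a polynomial-time algorithm that, given a rational $\lambda\in\R^d_+$, describes a distribution $\rho^\lambda$ on $\Theta$ with
\begin{equation}\label{eq:sampler}
\rho^\lambda_\theta\ge\mu_\theta/2\qquad\text{and}\qquad\mu_\theta G_\lambda(\theta)\le C\,D_\mu(\lambda)\,\rho^\lambda_\theta\qquad\text{for all }\theta.
\end{equation}
Given the description, one can sample from $\rho^\lambda$ and compute $\rho^\lambda_\theta/\mu_\theta$ in polynomial time.
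\end{definition}

\begin{proposition}[Persuasion reduces to score sampling]\label{prop:reduction}
Given a normalized instance of size $L$ and a score sampler with overhead $C$, a persuasive scheme with utility at least $(1-\eps)\OPT$ can be implemented in time polynomial in $L$, $C$ and $1/\eps$. Persuasiveness and the payment constraint hold for every outcome of the randomized preprocessing.
\end{proposition}

By Lemma~\ref{lem:shortlist} and Observation~\ref{obs:dual}, we need a distribution $\rho$ for which a sample is unlikely to have a small dual objective at \emph{any} multiplier. We assume throughout that $\eps\le1/5$, and prove the bound $(1-5\eps)\OPT$.

\subsection{What a sample can miss}
A sample may miss a set of states of small $\rho$-probability, however much that set contributes to $D_\mu$. Accordingly, for $0<\eta<1$ define the \emph{trimmed dual}
\[
D^{\rho,\eta}(\lambda)=\min\Big\{\sum_\theta\mu_\theta(1-\sigma_\theta)G_\lambda(\theta)\ :\ \sigma\in[0,1]^\Theta,\ \sum_\theta\rho_\theta\sigma_\theta\le\eta\Big\}.
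\]
Large samples are rarely below this quantity, while small samples are fairly often not far above it.

\begin{lemma}\label{lem:trim}
Fix $\lambda\in\R^d_+$ and let $\nu$ be a $(\rho,K)$-sample.
\begin{enumerate}
\item[(a)] $\Prob[D_\nu(\lambda)<D^{\rho,\eta}(\lambda)]\le2e^{-2K\eta^2}$.
\item[(b)] If $K\eta\le\eps/4$, then $\Prob[D_\nu(\lambda)\le(1+\eps)D^{\rho,\eta}(\lambda)]\ge\eps/4$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X(\theta)=\mu_\theta G_\lambda(\theta)/\rho_\theta\ge0$, so that $D_\nu(\lambda)$ is the sample mean of $X$.

(a) We use the Dvoretzky--Kiefer--Wolfowitz inequality \citep{Mas90}. It says that, except with probability $2e^{-2K\eta^2}$, the empirical distribution function of $X$ is everywhere within $\eta$ of the true one. In that case
\[
D_\nu(\lambda)\ge\int_0^\infty\big(\Prob_\rho[X>u]-\eta\big)^+du .
\]
The right side equals $\E_\rho[(1-\sigma)X]$ when $\sigma$ selects the top $\eta$ mass of $X$. So it is at least $D^{\rho,\eta}(\lambda)$.

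(b) Let $\sigma$ attain the minimum, and mark each entry $\theta^k$ independently with probability $\sigma_{\theta^k}$. Let $Y$ be $1/K$ times the sum of $X$ over the unmarked entries. Then $\E Y=D^{\rho,\eta}(\lambda)$. By Markov's inequality, $Y\le(1+\eps)\E Y$ with probability at least $\eps/(1+\eps)\ge\eps/2$. Also $Y=D_\nu(\lambda)$ unless some entry is marked, which has probability at most $K\eta\le\eps/4$.
\end{proof}

\subsection{Robust cuts}
The trimmed dual need not be convex, since the deleted states depend on $\lambda$. Even so, we can find an affine function that lies below it on $V$ and is nearly tight at a chosen point. The appeal to $d+1$ constraints below is modeled on the proof of the centerpoint theorem.

\begin{lemma}[Robust cut]\label{lem:cut}
Given $\zeta\in(0,1)$, one can compute $\eta>0$, with $1/\eta$ polynomial in $L$, $C$, $1/\eps$ and $\log(1/\zeta)$, such that the following holds. Given a rational $\lambda\in\Lambda_R$, a randomized algorithm, polynomial in these parameters and the length of $\lambda$, returns an affine function $\ell$. With probability at least $1-\zeta$,
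\begin{enumerate}
\item[(i)] $\ell(v)\le D^{\rho^\lambda,\eta}(v)$ for all $v\in V$, and
\item[(ii)] $\ell(\lambda)\ge(1-2\eps)D_\mu(\lambda)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\rho=\rho^\lambda$, and set
\[
\eta_0=\frac{\eps}{C(d+1)},\qquad
N=\Big\lceil\frac4\eps\ln\frac{2Q}\zeta\Big\rceil,\qquad
K_0=\Big\lceil\frac1{2\eta_0^2}\ln\frac{4NQ}\zeta\Big\rceil,\qquad
\eta=\frac\eps{4K_0}.
\]
Draw independent $(\rho,K_0)$-samples $\nu^1,\dots,\nu^N$. Find an affine function $\ell^*$ solving
\begin{equation}\label{eq:cutLP}
\max\ \ell^*(\lambda)\qquad\text{subject to}\qquad\ell^*\le D_{\nu^b}\ \text{ on }\Lambda_R\quad\text{for all }b\in[N],
\end{equation}
and return $\ell=\ell^*/(1+\eps)$. This program is feasible (take $\ell^*=0$) and bounded. It can be solved in polynomial time. Indeed, $\min_{\Lambda_R}(D_{\nu^b}-\ell^*)$ is a linear program of polynomial size in which $\ell^*$ appears only in the objective. Dualizing it turns the $b$-th constraint into a polynomial-size linear system in $\ell^*$ and auxiliary variables.

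For (i), fix $v\in V$. By Lemma~\ref{lem:trim}(b), some $b$ has $D_{\nu^b}(v)\le(1+\eps)D^{\rho,\eta}(v)$, except with probability $(1-\eps/4)^N\le\zeta/(2Q)$. A union bound gives (i) with probability at least $1-\zeta/2$.

For (ii), Lemma~\ref{lem:trim}(a) and a union bound show that, with probability at least $1-\zeta/2$,
\[
D_{\nu^b}(v)\ge D^{\rho,\eta_0}(v)\qquad\text{for all }b\in[N],\ v\in V.
\]
By Lemma~\ref{lem:vertices}(a), it suffices to impose the constraints of \eqref{eq:cutLP} on $V$. Linear programming duality then gives
\[
\ell^*(\lambda)=\min\Big\{\sum_{b,v}\alpha_{b,v}D_{\nu^b}(v)\ :\ \alpha\ge0,\ \sum_{b,v}\alpha_{b,v}=1,\ \sum_{b,v}\alpha_{b,v}v=\lambda\Big\}.
\]
Take an optimal $\alpha$ with at most $d+1$ nonzero entries. For each $v$ occurring in its support, let $\sigma^v$ attain the minimum defining $D^{\rho,\eta_0}(v)$. Let $\sigma$ be the pointwise maximum of these $\sigma^v$, so that $\sum_\theta\rho_\theta\sigma_\theta\le(d+1)\eta_0$. Using non-negativity of $G$, then convexity, and then \eqref{eq:sampler}, we obtain
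\begin{align*}
\ell^*(\lambda)&\ge\sum_\theta\mu_\theta(1-\sigma_\theta)\sum_{b,v}\alpha_{b,v}G_v(\theta)
\ge\sum_\theta\mu_\theta(1-\sigma_\theta)G_\lambda(\theta)\\
&\ge\big(1-C(d+1)\eta_0\big)D_\mu(\lambda)=(1-\eps)D_\mu(\lambda).
\end{align*}
Finally, $(1-\eps)/(1+\eps)\ge1-2\eps$.
\end{proof}

\subsection{Choosing the decoys}
We use the following form of the ellipsoid method. Appendix~\ref{app:missing} derives it from the standard one.

\begin{lemma}\label{lem:ellipsoid}
Let $X$ be a nonempty polytope given by rational inequalities, and let $\delta\in(0,1)$. There are a bound $T$, polynomial in the length of $X$ and $\log(1/\delta)$, and an oracle-polynomial algorithm as follows. The algorithm queries at most $T$ points $\lambda^t\in X$, each of length at most $T$, and receives a rational affine function $\ell_t$ after each query. Whatever the answers, for every $\lambda\in X$ there are $t$ and $\lambda'\in X$ with
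\[
\ell_t\big((1-\delta)\lambda+\delta\lambda'\big)\ge\ell_t(\lambda^t).
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Run Lemma~\ref{lem:ellipsoid} with $X=\Lambda_R$ and $\delta=\eps/(4nB^2R^2)$. Answer each query by Lemma~\ref{lem:cut}, with $\zeta=\eps/T$ and fresh randomness. Let $\rho$ be the uniform mixture of the distributions $\rho^{\lambda^t}$ over the queries made. Use the shortlist scheme with this $\rho$ and
\[
K=\Big\lceil\frac{T^2}{2\eta^2}\ln\frac{2Q}\eps\Big\rceil .
\]
All of this takes polynomial time. Lemma~\ref{lem:shortlist} gives persuasiveness and the payment constraint, whichever $\rho$ was found.

It remains to bound $\E[\OPT(\nu)]$ for a $(\rho,K)$-sample $\nu$. Since $\OPT(\nu)\ge0$, we may assume $\OPT>0$, and hence $\OPT\ge1/(BR)$. With probability at least $1-\eps$, every cut satisfies (i) and (ii). By Lemma~\ref{lem:trim}(a), with probability at least $1-\eps$ we also have $D_\nu\ge D^{\rho,\eta/T}$ on all of $V$. Suppose both events occur.

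Because $\rho\ge\rho^{\lambda^t}/T$, any $\sigma$ allowed in the definition of $D^{\rho,\eta/T}$ is allowed in that of $D^{\rho^{\lambda^t},\eta}$. Therefore
\[
D_\nu(v)\ge D^{\rho,\eta/T}(v)\ge D^{\rho^{\lambda^t},\eta}(v)\ge\ell_t(v)\qquad\text{for all $t$ and all }v\in V.
\]
By Lemma~\ref{lem:vertices}(a), $D_\nu\ge\ell_t$ throughout $\Lambda_R$. Also, $\nu$ has mass at most $2$ because $\rho\ge\mu/2$. Since $G_\lambda\le2BnR$ on $\Lambda_R$, we get $0\le D_\nu\le4BnR$ there.

Let $\lambda$ minimize $D_\nu$ over $\Lambda_R$, and take $t$ and $\lambda'$ from Lemma~\ref{lem:ellipsoid}. By weak duality, (ii), and the convexity of $D_\nu$,
\begin{align*}
(1-2\eps)\OPT\le(1-2\eps)D_\mu(\lambda^t)\le\ell_t(\lambda^t)
&\le D_\nu\big((1-\delta)\lambda+\delta\lambda'\big)\\
&\le\OPT(\nu)+4\delta BnR\le\OPT(\nu)+\eps\,\OPT .
\end{align*}
So $\OPT(\nu)\ge(1-3\eps)\OPT$ with probability at least $1-2\eps$. It follows that $\E[\OPT(\nu)]\ge(1-5\eps)\OPT$.
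\end{proof}

\begin{corollary}\label{cor:value}
If $C$ is polynomial in $L$, then $\OPT$ has a fully polynomial randomized approximation scheme (FPRAS).
\end{corollary}
\begin{proof}
Output $Y=\OPT(\nu)$. We have $\E Y\le\OPT$, since $\E Y$ is the utility of a persuasive scheme. The proof above gives $\E(\OPT-Y)^+\le5\eps\,\OPT$. Hence $\E|Y-\OPT|\le10\eps\,\OPT$, and Markov's inequality applies.
\end{proof}

\section{Independent Actions}
\label{sec:independent}

For independent actions, each score is a sum of functions of single coordinates. The positive part of such a sum can be sampled by the rounded dynamic programs used to count knapsack solutions \citep{GKM11}. We prove the version we need in Appendix~\ref{app:missing}.

\begin{lemma}\label{lem:knapsack}
Let $w(\theta)=\prod_jw_j(\theta_j)$ and $f(\theta)=\sum_jf_j(\theta_j)$, where the $w_j\ge0$ and the $f_j$ are explicit rational functions on $[m]$. In polynomial time one can compute a number $Z$ with
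\[
\sum_\theta w(\theta)f(\theta)^+\le Z\le4\sum_\theta w(\theta)f(\theta)^+ .
\]
If $Z>0$, one also obtains a distribution $\pi$, supported where $w>0$, with $w(\theta)f(\theta)^+\le Z\pi(\theta)$ for all $\theta$. It can be sampled and evaluated in polynomial time.
\end{lemma}

We handle the maximum over actions by mixing, as \citet{KL83} do for unions of sets.

\begin{proposition}[Approximation scheme for independent actions]\label{prop:main}
Fix any of the four payment models. For independent actions with arbitrary rational payoffs and any $\eps\in(0,1)$, an exactly persuasive scheme with utility at least
\[
\OPT-\eps\,(\OPT-\FULL)
\]
can be implemented in time polynomial in the input length and $1/\eps$. Moreover, $\OPT-\FULL$ has an FPRAS.
\end{proposition}
\begin{proof}
Clear denominators and subtract $s_\theta(i^*(\theta))$ from all sender payoffs in state $\theta$. The result is a normalized instance of polynomial size whose optimum is, up to the scaling, $\OPT-\FULL$. By Proposition~\ref{prop:reduction} and Corollary~\ref{cor:value}, it suffices to give it a score sampler with overhead $8n$.

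Partition $\Theta$ into the at most $nm$ events $E=\{i^*(\theta)=i,\ \theta_i=k\}$. Each is a product set: it fixes $\theta_i$, and restricts every other $\theta_j$ to the types that lose to type $k$ of action $i$. The subtracted payoff is constant on $E$. So for each action $a$, the score $F_\lambda(\theta,a)$ agrees on $E$ with a sum of functions of single coordinates.

Apply Lemma~\ref{lem:knapsack} to this sum and to $w=\mu\cdot\one_E$, obtaining $Z_{E,a}$ and $\pi_{E,a}$. Let $Z=\sum_{E,a}Z_{E,a}$. Since $F_\lambda(\theta,a)^+\le G_\lambda(\theta)$, we have $Z\le4nD_\mu(\lambda)$. If $Z=0$, then $G_\lambda$ vanishes and we take $\rho^\lambda=\mu$. Otherwise let
\[
\rho^\lambda=\frac12\mu+\frac1{2Z}\sum_{E,a}Z_{E,a}\pi_{E,a},
\]
omitting the terms with $Z_{E,a}=0$. Then
\[
\mu_\theta G_\lambda(\theta)\le\sum_{E,a}\mu_\theta\one_E(\theta)F_\lambda(\theta,a)^+\le2Z\rho^\lambda_\theta\le8nD_\mu(\lambda)\rho^\lambda_\theta .\qedhere
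\]
\end{proof}

The same argument allows the actions to be correlated through shared features.

\begin{corollary}
Let $\mu$ be an explicit mixture of product distributions on any number of coordinates. Suppose every payoff is an explicit sum of functions of single coordinates, and sender payoffs are non-negative. Then, in each payment model, a persuasive scheme with utility at least $(1-\eps)\OPT$ can be implemented in time polynomial in the input length and $1/\eps$.
\end{corollary}
\begin{proof}
After clearing denominators the instance is already normalized. Build the sampler as above, with the weighted components of the mixture in place of the measures $\mu\cdot\one_E$.
\end{proof}

\section{Hardness of Optimal Signaling}
\label{sec:hard}

Hardness of the optimal value does not by itself make the optimal scheme hard to sample, since sampling estimates the value only to inverse-polynomial accuracy. We therefore build instances in which the recommendation in one state answers a hard question. Like \citet{GNR15} and \citet{DX16}, we pass through the membership problem for a polytope whose support function is $\#\mathsf P$-hard to compute.

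\begin{proposition}[No efficient optimal scheme]\label{prop:hard}
Consider independent actions with at most three types each and payoffs in $[-2,9]$.
\begin{enumerate}
\item[(a)] Fix any of the four payment models. Suppose a persuasive scheme with utility at least $\OPT-\eps$ can be implemented in time polynomial in the input length and $\log(1/\eps)$. Then $\mathsf P^{\#\mathsf P}=\mathsf{BPP}$. In particular, this follows if an optimal scheme can be implemented in polynomial time.
\item[(b)] Suppose that, without payments, an optimal scheme with \emph{arbitrary} signals can be sampled in polynomial time, with no need to name the receiver's response. Then $\mathsf P^{\#\mathsf P}\subseteq\mathsf{BPP}^{\mathsf{NP}}$, so the polynomial hierarchy collapses.
\end{enumerate}
\end{proposition}

\subsection{One instance for all four payment models}
Let $x$ be uniform on $\{0,1\}^h$, and let $\kappa>0$ be rational. For $c\in\R^h$ define
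\[
g(c)=\min_{\chi:\{0,1\}^h\to[0,1]}\ \max_{j\in[h]}\ \E\big[(\kappa+\chi(x))(x_j-c_j)\big].
\]
Let $c_{\min}=\kappa/(2\kappa+2)$. Given rational $c\in[c_{\min},1]^h$ and $\gamma\in(0,1]$, we will distinguish $g(c)\le-\gamma$ from $g(c)\ge\gamma$. Set
\[
\beta=\gamma/4,\qquad z=\kappa+\beta+1,\qquad\omega=c_{\min}2^{-h},\qquad\tau=\frac\omega{2(\kappa+1)},\qquad\xi=\frac{\tau\beta2^{-h}}6 .
\]
The instance has $h+3$ independent actions.
\begin{itemize}
\item The \emph{target} $0$ gives the receiver $0$. Its type is \emph{good}, \emph{probe} or \emph{bad}, with probabilities $\kappa/z$, $\beta/z$, $1/z$ and sender payoffs $\tau$, $\tau/2$, $0$.
\item Each \emph{rival} $j\in[h]$ has type $x_j$. It gives the receiver $x_j-c_j\in[-1,1]$ and the sender $-2$.
\item Each of two \emph{sinks} $a,a'$ is equally likely to be \emph{plain}, \emph{high} or \emph{favored}. The (sender, receiver) payoffs of these types are $(0,0)$, $(2,3)$ and $(9,0)$.
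\end{itemize}
The sinks absorb the states in which the target is not recommended. Their payoffs are chosen so that money does not help the sender.

We drop the subscript $\theta$. Let $F_a=s(a)+r(a)-r(a')$, define $F_{a'}$ symmetrically, and let $M=\max(F_a,F_{a'})$. Up to exchanging the sinks, the values are as follows.
\[
\begin{array}{c|cccccc}
\text{type of }a&\text{plain}&\text{high}&\text{favored}&\text{high}&\text{favored}&\text{favored}\\
\text{type of }a'&\text{plain}&\text{plain}&\text{plain}&\text{high}&\text{high}&\text{favored}\\\hline
(F_a,F_{a'})&(0,0)&(5,-3)&(9,0)&(2,2)&(6,5)&(9,9)
\end{array}
\]
Let $\mathcal E$ be the event, of probability $1/9$, that both sinks are plain. Then $M=0$ on $\mathcal E$ and $M\ge2$ off $\mathcal E$.

On $\mathcal E$, the probability of recommending the target is given by a triple $\psi=(\psi_G,\psi_P,\psi_B)$ of functions $\{0,1\}^h\to[0,1]$, one for each type of the target. Define
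\begin{gather*}
\val(\psi)=\tau\,\E\big[\kappa\psi_G+\tfrac\beta2\psi_P\big],\qquad
\Delta(\psi)=\Big(\max_j\E\big[(\kappa\psi_G+\beta\psi_P+\psi_B)(x_j-c_j)\big]\Big)^+,\\
W(\psi)=\val(\psi)-\Delta(\psi),\qquad W^*=\max\{\val(\psi):\Delta(\psi)=0\}.
\end{gather*}

\begin{lemma}\label{lem:gadget}
\leavevmode
\begin{enumerate}
\item[(a)] Every $\psi$ satisfies $W(\psi)+\Delta(\psi)/2\le W^*$.
\item[(b)] A persuasive scheme $\phi$ with any payments, whose triple is $\psi$, has utility at most
\[
\E M+\frac{W(\psi)}{9z}-\frac12\E\big[\phi(0)\one_{\mathcal E^c}\big]-\sum_{j\in[h]}\E[\phi(j)] .
\]
\item[(c)] In all four payment models, $\OPT=\E M+W^*/(9z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Write $\Delta=\Delta(\psi)$. Let $\psi^\circ$ be the indicator that the target is bad and $x=0$. For $\psi^\circ$, each expectation in the definition of $\Delta$ is at most $-\omega$. So $\psi'=(\omega\psi+\Delta\psi^\circ)/(\omega+\Delta)$ has $\Delta(\psi')=0$. Since $\val(\psi)\le\tau(\kappa+1)=\omega/2$, we get
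\[
W^*\ge\val(\psi')\ge\val(\psi)(1-\Delta/\omega)\ge\val(\psi)-\Delta/2 .
\]

(b) Consider deviations from each sink to the other sink, and from each rival to the target. These show that recommending a sink earns, net of payments, at most its value $F_a$ or $F_{a'}$, which is at most $M$. Recommending rival $j$ earns at most $s(j)+r(j)\le-1\le M-1$. Both statements hold in expectation, so the utility is at most
\[
\E M+\E[\phi(0)(s(0)-M)]-P(0)-\sum_{j\in[h]}\E[\phi(j)] .
\]
A deviation from the target to a sink gives $P(0)\ge0$. Together with deviations to the rivals, and $|r(j)|\le1$, this gives
\[
P(0)\ge\frac{\Delta(\psi)}{9z}-\E[\phi(0)\one_{\mathcal E^c}] .
\]
On $\mathcal E$, the term $\E[\phi(0)(s(0)-M)]$ contributes $\val(\psi)/(9z)$. Off $\mathcal E$, we have $s(0)-M+1\le\tau-1\le-1/2$. The bound follows.

(c) Parts (a) and (b) give the upper bound. For the lower bound, take $\psi$ attaining $W^*$ and make no payments. On $\mathcal E$, recommend the target according to $\psi$. In every other case, recommend the sink with the larger of $F_a,F_{a'}$, breaking ties uniformly.

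The target's recommendation is persuasive, since $\Delta(\psi)=0$ and both sinks give the receiver $0$ on $\mathcal E$. For sink $a$, the table gives
\[
\E[\phi(a)(r(a)-r(a'))]=\frac{3-3}9=0,\qquad\E[\phi(a)r(a)]=3\Big(\frac19+\frac1{18}\Big)=\frac12 .
\]
By symmetry $\E[\phi(a)]\le1/2$, and the target and the rivals never give the receiver more than $1$. So this recommendation is persuasive too, as is that of $a'$. By the first identity, the sinks earn the sender $\E[\phi(a)F_a+\phi(a')F_{a'}]=\E M$. The target earns her $W^*/(9z)$.
\end{proof}

\subsection{Reading the answer from one state}
Let $\theta^\circ$ be the state in $\mathcal E$ in which the target has the probe type and $x=\one$, the all-ones vector. A scheme recommends the target in this state with probability $\psi_P(\one)$.

\begin{lemma}\label{lem:probe}
In any of the four models, take a persuasive scheme with utility at least $\OPT-\xi/(9z)$. If $g(c)\le-\gamma$, then $\psi_P(\one)\ge2/3$. If $g(c)\ge\gamma$, then $\psi_P(\one)\le1/3$.
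\end{lemma}
\begin{proof}
By Lemma~\ref{lem:gadget}, $W(\psi)\ge W^*-\xi$ and $\Delta(\psi)\le2\xi\le\gamma/4$.

Suppose $g(c)\le-\gamma$, and let $\chi$ attain the minimum defining $g(c)$. Since $\beta\le\gamma$, the triple $(1,1,\chi)$ has $\Delta=0$. Hence $W^*=\tau(\kappa+\beta/2)$, and
\[
W^*-\xi\le\val(\psi)\le W^*-\tfrac12\tau\beta2^{-h}\big(1-\psi_P(\one)\big)=W^*-3\xi\big(1-\psi_P(\one)\big).
\]
This gives $\psi_P(\one)\ge2/3$.

Suppose $g(c)\ge\gamma$. Then some $j$ has $\E[(\kappa+\psi_B)(x_j-c_j)]\ge\gamma$. Comparing with $\Delta(\psi)\le\gamma/4$ gives
\[
\kappa\,\E[1-\psi_G]\ge\gamma-\gamma/4-\beta\ge\beta .
\]
We can therefore set $\psi_P(\one)$ to zero and raise $\psi_G$ so that $\kappa\,\E\psi_G$ grows by exactly the weight removed, namely $\beta2^{-h}\psi_P(\one)$. Weight moves only from $\one$ to points $x\le\one$, so $\Delta$ does not increase. The value increases by $3\xi\psi_P(\one)$. The new triple has $W\le W^*$ by Lemma~\ref{lem:gadget}(a), so $3\xi\psi_P(\one)\le\xi$.
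\end{proof}

\subsection{The reduction}
Let $X\subseteq\R^h$ be compact and convex. A \emph{weak membership oracle} for $X$ takes rational $y$ and $\delta>0$. It asserts either that $y$ is within distance $\delta$ of $X$, or that the $\delta$-ball around $y$ is not contained in $X$. We use the following theorem \citep[Section~4.3]{GLS88}. Given such an oracle, a ball inside $X$ and a ball containing $X$, one can approximate the minimum of a rational linear function over $X$ to additive error $\delta'$, in oracle time polynomial in the input length and $\log(1/\delta')$.

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
(a) Let $X_\kappa=\{c\in[0,1]^h:g(c)\le0\}$. This is the set of points of the cube that dominate some mean $\E[(\kappa+\chi)x]/\E[\kappa+\chi]$. These means form a linear-fractional image of a cube, so $X_\kappa$ is compact and convex. Also $[1/2,1]^h\subseteq X_\kappa\subseteq[c_{\min},1]^h$.

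We first simulate a weak membership oracle for $X_\kappa$. Points $y\notin[c_{\min},1]^h$ are rejected at once. Otherwise, build the instance with $c=y$ and $\gamma=\min(1,\kappa\delta/h)$. Run the assumed algorithm repeatedly on $\theta^\circ$ with $\eps=\xi/(9z)$, which has polynomial length. By Lemma~\ref{lem:probe}, a majority vote certifies, with exponentially small error probability, either $g(y)<\gamma$ or $g(y)>-\gamma$.

Adding $u=\gamma/\kappa\le\delta/h$ to every coordinate lowers $g$ by at least $\gamma$. If $g(y)<\gamma$, then $y+u\one$, with its coordinates capped at $1$, lies in $X_\kappa$. If $g(y)>-\gamma$, then $y-u\one\notin X_\kappa$. Both points are within $\delta$ of $y$, so in each case we have a valid answer.

Now let $w\in\mathbb Z_+^h$ and $\bar w=\frac12\sum_jw_j$. We can approximate $t^*=\min_{c\in X_\kappa}w\cdot c$ to polynomially many bits. We have $t^*\le t$ if and only if some $\chi$ satisfies $\E[(\kappa+\chi)(w\cdot x-t)]\le0$. Optimizing $\chi$ pointwise shows that $t^*$ is the root of
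\[
H(t)=\E(t-w\cdot x)^+-\kappa(\bar w-t).
\]
This function is strictly increasing and $(1+\kappa)$-Lipschitz.

For an integer $0\le t<\bar w$, consider the integer $A(t)=\sum_x(t-w\cdot x)^+\le2^ht$. Given an integer $k\ge0$, choose
\[
\kappa=\frac{k+1/2}{2^h(\bar w-t)},\qquad\text{so that}\qquad H(t)=2^{-h}\big(A(t)-k-\tfrac12\big).
\]
Then $|t^*-t|\ge2^{-h-1}/(1+\kappa)$, and $t^*<t$ exactly when $A(t)>k$. Binary search on $k$ therefore computes $A(t)$.

Finally, $A(t+1)-A(t)=|\{x:w\cdot x\le t\}|$. Appending an item of weight $2t+4$ ensures $t+1<\bar w$ and does not change this count. So we have counted knapsack solutions, a $\#\mathsf P$-complete problem, in randomized polynomial time.

(b) Replacing each signal by the receiver's response gives an optimal direct scheme. By Lemma~\ref{lem:gadget}, this scheme never recommends a rival, and it recommends the target only on $\mathcal E$. Call a signal \emph{local} if it is never sent outside $\mathcal E$. Every signal inducing the target is local. If a local signal induces a sink, we may reassign it to the target, because on $\mathcal E$ the target gives the receiver the same payoff and the sender no less.

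Hence some optimal direct scheme recommends the target exactly when the signal is local. Non-locality is in $\mathsf{NP}$: guess a state outside $\mathcal E$ and the random choices of the algorithm. So the proof of (a) goes through with an $\mathsf{NP}$ oracle. The collapse follows from $\mathsf{PH}\subseteq\mathsf P^{\#\mathsf P}$ \citep{Tod91} and $\mathsf{BPP}^{\mathsf{NP}}\subseteq\Sigma_3^{\mathsf p}$.
\end{proof}

\section{Conclusion}
For independent actions, and in all four payment models, exactly persuasive schemes come within a $(1-\eps)$ factor of the optimal gain over full revelation in fully polynomial time. Sampling an optimal scheme is $\#\mathsf P$-hard. The algorithm uses the dual to decide which states deserve to be sampled, and it applies to any prior that has a score sampler.

Several questions remain. Our polynomial is large, and we have not tried to optimize it. Our estimate of the optimal value is randomized, and we do not know a deterministic one. Our payments depend on the shortlist, which the model permits, but one might prefer a single price per action posted in advance. Finally, we have treated only one receiver. In the multi-receiver model of \citet{DNPW19} there are exponentially many action profiles, and it would be interesting to know when a similar reduction applies.

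\appendix
\section{Missing proofs}
\label{app:missing}

\begin{proof}[Proof of Lemma~\ref{lem:ellipsoid}]
If $X$ is a point, query it. Otherwise work in rational coordinates on the affine hull of $X$, and let $k$ be its dimension. The volume of $X$ in these coordinates is at least inverse exponential in a polynomial of its length.

Run the central-cut ellipsoid method \citep[Theorem~3.2.1]{GLS88}. Given a cut through each successive center, it maintains an ellipsoid containing every point of the initial ball that satisfies all the cuts. It reaches any prescribed volume in a number of steps polynomial in the dimension and the logarithm of the volume ratio. The centers are rounded to a polynomial number of bits, independent of the cuts.

Start from a ball containing $X$. If a center lies outside $X$, cut with a violated inequality of $X$. Otherwise query it, and call it $\lambda^t$. If $\ell_t$ is constant on $X$, stop, as the conclusion is then immediate. If not, cut with $\ell_t(\cdot)\le\ell_t(\lambda^t)$. Stop once the volume is below $\delta^k\operatorname{vol}(X)$.

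For any $\lambda\in X$, the set $(1-\delta)\lambda+\delta X$ has volume $\delta^k\operatorname{vol}(X)$. So one of its points lies outside the final ellipsoid. That point is in $X$, and hence it violates a cut that came from a query.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:knapsack}]
Let there be $p$ coordinates. By scaling we may assume that the $f_j$ take integer values in $[-U,U]$. For $y>0$, let $\langle y\rangle$ be the least integer power of $1+1/p$ that is at least $y$, and let $\langle0\rangle=0$. Define $H_j$ on the integers in $[-jU,jU]$ by
\[
H_p(u)=\langle u^+\rangle,\qquad S_j(u)=\sum_{k\in[m]}w_j(k)H_j\big(u+f_j(k)\big),\qquad H_{j-1}(u)=\langle S_j(u)\rangle .
\]
Let $Z=H_0(0)$. There are $p+1$ roundings, all upward, and $(1+1/p)^{p+1}\le4$. This gives the stated bounds on $Z$.

Each $H_j$ is non-decreasing. Its nonzero values are powers of $1+1/p$ whose logarithms are bounded in absolute value by a polynomial in the input length. So $H_j$ is a step function with polynomially many steps. Given $H_j$, the steps of $H_{j-1}$ can be found by binary search. Hence all the $H_j$ are computable in polynomial time.

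Suppose $Z>0$. To sample from $\pi$, start with $u_0=0$. For $j=1,\dots,p$, choose $\theta_j=k$ with probability
\[
\frac{w_j(k)\,H_j\big(u_{j-1}+f_j(k)\big)}{S_j(u_{j-1})},
\]
and set $u_j=u_{j-1}+f_j(\theta_j)$. Every visited point has $H_j(u_j)>0$, so no denominator vanishes. The probability $\pi(\theta)$ is the product of these ratios, and can be computed exactly.

If $w(\theta)f(\theta)^+>0$, then all the terms along the path of $\theta$ are positive. Since $S_j\le H_{j-1}$, the product telescopes:
\[
\pi(\theta)\ge\prod_{j=1}^p\frac{w_j(\theta_j)H_j(u_j)}{H_{j-1}(u_{j-1})}=\frac{w(\theta)H_p(f(\theta))}{Z}\ge\frac{w(\theta)f(\theta)^+}{Z}.\qedhere
\]
\end{proof}

\end{document}
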